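# Tight Size Lower Bounds for Tseitin Formulas on All Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Tseitin formula asks for a set of edges with prescribed degree parities whose sum is odd. Dynamic programming refutes it in regular resolution, in size exponential in the width of the graph. Alekhnovich and Razborov asked whether unrestricted resolution can ever do substantially better. We show that it cannot. For every connected graph $G$, every resolution refutation has size $2^{\Omega(\mathrm{tw}(G))}$. For bridgeless graphs, treewidth can be replaced by carving width, which matches the upper bound for all vertex degrees. The same bounds hold for polynomial calculus in characteristic other than 2, and for sum-of-squares. Hence all these systems are polynomially equivalent to regular resolution on Tseitin formulas.

## 1 Introduction

In this paper we study how the size of a refutation of a Tseitin formula depends on the underlying graph. Let $G=(V,E)$ be connected, and give each vertex a *charge* $c(v)\in\{0,1\}$, with odd total. The formula $T(G,c)$ has a Boolean variable for each edge. It requires the variables around each vertex $v$ to sum to $c(v)$ modulo 2. Every edge is counted twice, so the formula is unsatisfiable. These formulas go back to Tseitin [Tse68] and are among the standard hard examples in proof complexity.

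Alekhnovich and Razborov [AR11] gave regular resolution refutations of size $2^{O(\mathrm{cw}(G))}|V|^{O(1)}$. Here $\mathrm{cw}(G)$ is the *carving width*, the analogue of the treewidth $\mathrm{tw}(G)$ for edge cuts. The two parameters agree up to a constant factor when the maximum degree $\Delta$ is bounded. They proved a matching lower bound for a restricted class of graphs, and left the general case open. A general matching bound would make resolution automatizable on Tseitin formulas. It would also confirm, up to a polynomial, Urquhart's conjecture [Urq87] that their shortest refutations are regular.

For *regular* resolution, a sequence of works [IRSS21, CM23, IRS22] reached the bound $2^{\Omega(\mathrm{tw}(G))}$. Those proofs pass through read-once models of computation, and so rely on regularity.

For unrestricted resolution, tight bounds were known for special graphs, such as expanders [Urq87] and grids [DR01]. We know of two bounds for all graphs. The size–width relation [BW01] becomes trivial when the treewidth is below $\sqrt{|V|}$. Passing to a grid minor [GIRS23] loses the exponent of the Excluded Grid Theorem. That exponent was recently improved to $1/6-o(1)$ [Haj26], and it cannot exceed $1/2$ [RST94]. Table 1 collects these results.

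| Graphs | Proof system | Size lower bound | References |
|---|---|---|---|
| Bounded-degree expanders | resolution | $2^{\Omega(\lvert V\rvert)}$ | [Urq87] |
| Bounded-degree expanders | polynomial calculus, sum-of-squares | $2^{\Omega(\lvert V\rvert)}$ | [BGIP01, Gri01, IPS99, AH19] |
| $(k\times k)$-grids | resolution | $2^{\Omega(k)}$ | [DR01] |
| Bounded degree | resolution | $2^{\Omega(\mathrm{tw}^2/\lvert V\rvert)}$ | [BW01, AR11] |
| All | resolution | $2^{\mathrm{tw}^{\Omega(1)}}$ | [GIRS23] |
| All | regular resolution | $2^{\Omega(\mathrm{tw})}$ | [IRS22] |
| All | resolution, polynomial calculus, sum-of-squares | $2^{\Omega(\mathrm{tw})}$ | this paper |
| Bridgeless | the same three systems | $2^{\Omega(\mathrm{cw})}$ | this paper |

*Table 1: Lower bounds for Tseitin formulas on connected graphs.*

### 1.1 Our Results and Informal Overview of Techniques

Size means the number of clauses in resolution, and the number of monomials in the other systems. Polynomial calculus is always over a field of characteristic other than 2.

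**Theorem 1.1.** *Let $G$ be connected. Every refutation of $T(G,c)$ in resolution, polynomial calculus or sum-of-squares has size $2^{\Omega(\mathrm{tw}(G))}$. If $G$ has no bridge, then the size is $2^{\Omega(\mathrm{cw}(G))}$. The implied constants are absolute.*

To our knowledge, the second bound is new even for regular resolution when degrees are unbounded. Both restrictions are needed. In characteristic 2, Gaussian elimination gives short refutations on bounded-degree graphs. A star has large carving width, but unit propagation refutes its formula.

We write $|T(G,c)|$ for the number of clauses in the formula.

**Corollary 1.2.** *Let $G$ be connected.*

1. *If $T(G,c)$ has a refutation of size $s$ in one of the three systems, then a regular resolution refutation can be found in time $(|T(G,c)|+s)^{O(1)}$.*
2. *If $G$ has no bridge, then the minimum size of a refutation is $2^{\Theta(\mathrm{cw}(G)+\log|V|)}$, in regular resolution and in each of the three systems.*

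This answers the question of Alekhnovich and Razborov. It confirms Urquhart's conjecture up to a polynomial; we do not address its exact form.

We use the random restriction method [BP96, DR01]. We would like to fix each variable with constant probability, which eliminates all long clauses of a short refutation. The remaining graph must still be hard for short clauses. In an expander we can delete edges independently. In a general graph, independent deletions may sever every long thin part and leave nothing hard.

Our construction resembles one in Nimavat's thesis [Nim23, Section 3.6], based on joint work with Chuzhoy [CN19]. To embed a minor into an expander, they divide the host into two parts with different jobs. The first part only has to be *connected*, and its spanning tree is chopped into groups. The second part has to *expand*, and it joins the groups together.

Our division is similar, with both parts random. The connected part is a spanning tree $\tau$ that avoids each edge with probability at least $1/3$. The expanding part is an independent random half of the edges. All other variables are fixed at random.

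A short clause mentions a small set $U$ of edges, and these edges chop $\tau$ into at most $|U|+1$ groups. There are only $2^{|U|}$ ways to split the groups in two, however large $G$ is. The expanding part crosses every balanced split outside $U$, except with exponentially small probability.

We never embed a hard graph, and we never show that the remaining graph has large width. The refutation is fixed first, so the remaining graph only has to withstand the clauses that occur in it. This is how we avoid the losses that come with minors.

Several ingredients are borrowed. The union bound over groups is the sprinkling argument of Ajtai, Komlós and Szemerédi [AKS82]. The random tree combines an observation of Jaeger [Jae79] with dependent rounding [CVZ10]. Our reduction to 3-edge-connected graphs parallels a step in [CM23]. The linear functional in Section 6 comes from the degree lower bounds of [BGIP01, Gri01].

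### 1.2 Organization

Section 2 contains the preliminaries. In Section 3 we derive Theorem 1.1 and Corollary 1.2 from three lemmas, which are proved in Sections 4, 5 and 6. Some routine proofs appear in Appendix A.

## 2 Preliminaries

Graphs are finite, undirected and loopless. They have at least two vertices and may have parallel edges. For $S\subseteq V$, we let $\delta_G(S)$ be the set of edges with exactly one endpoint in $S$, and we drop the subscript when the graph is clear. A *cut* is an edge set of this form, possibly empty. We have $\delta(S)\triangle\delta(S')=\delta(S\triangle S')$. In a connected graph, $\delta(S)$ determines $S$ up to complementation.

**Carving width.** Split $V$ into two non-empty parts, and continue recursively until only single vertices remain. The carving width is the least $k$ for which this can be done so that every set $X$ that appears has $|\delta(X)|\le k$. Clearly $\mathrm{cw}(G)\ge\Delta$. It is standard that $\mathrm{tw}(G)=O(\mathrm{cw}(G))$.

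**Tseitin formulas.** We write $c(S)$ for the total charge of $S$ modulo 2. An assignment $x\in\{0,1\}^E$ *violates* $v$ if $\sum_{e\in\delta(v)}x_e\not\equiv c(v)\pmod 2$. The formula has one clause for each of the $2^{\deg(v)-1}$ violating assignments to $\delta(v)$.

We often *solve along* a rooted forest. Given the values of all other edges, we set the forest edges, leaves first, so that no non-root vertex of the forest is violated.

**Algebraic refutations.** We treat all proof systems at once. A *literal* is $x_e$ or $1-x_e$. A *term* $t$ is a product of literals of distinct edges, viewed as a function on $\{0,1\}^E$. We denote its set of edges by $\mathrm{var}(t)$.

A term $t$ is an *axiom at $v$* if every assignment with $t=1$ violates $v$. In this case $\delta(v)\subseteq\mathrm{var}(t)$, since otherwise flipping one variable would satisfy $v$ and keep $t=1$.

**Definition.** Let $\mathbb F$ be a field of characteristic other than 2. An *algebraic refutation* is a sequence of functions $\{0,1\}^E\to\mathbb F$, called *lines*, each written as a linear combination of terms. Every line is one of the following:

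- an axiom, written as a single term;
- a linear combination of earlier lines;
- the product of an earlier line and a literal.

The last line is the constant 1. If $\mathbb F=\mathbb R$, it may instead equal $1+\sum_j q_j^2$, where each $q_j$ is also written as a linear combination of terms. The *size* is the number of distinct terms written.

We allow polynomial calculus and sum-of-squares to use separate variables for negated literals, which only helps the prover. Each monomial is then a term or the zero function. A polynomial calculus refutation is thus an algebraic refutation of no larger size. So is a sum-of-squares refutation, which is an identity $-1=\sum_jq_j^2+\sum_i\lambda_it_i$ with axioms $t_i$.

The next two observations are proved in Appendix A.

**Observation 2.1.** *A resolution refutation with $s$ clauses yields an algebraic refutation of size at most $3|E|s$. Its axioms correspond to the initial clauses used.*

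**Observation 2.2.** *Let $G$ be connected, and let $r(v)$ be the number of components of $G-v$. Every algebraic refutation of $T(G,c)$ uses at least $\sum_v 2^{\deg(v)-r(v)}\ge|E|+1$ distinct axioms.*

**Projections.** Let $H$ be a connected graph with $V(H)\subseteq V(G)$. A *projection* of $T(G,c)$ onto $T(H,c')$ is a map $\sigma$ that replaces each variable of $G$ by a constant or by a literal of $H$. We require that, for every assignment $y$ to $E(H)$, the assignments $\sigma(y)$ and $y$ violate the same set of vertices. Projections are closed under composition.

**Observation 2.3.** *Applying $\sigma$ to an algebraic refutation of $T(G,c)$ gives an algebraic refutation of $T(H,c')$. Its terms are the non-zero functions $t\circ\sigma$, where $t$ ranges over the original terms.*

**Proof.** A term becomes a term or zero, and an axiom becomes an axiom or zero. Multiplication by a literal becomes multiplication by a literal or a constant. Linear combinations and the form of the last line are preserved. ∎

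We need two known results. The first is used only in Corollary 1.2.

**Theorem 2.4 ([AR11]).** *Let $\varphi$ be an unsatisfiable CNF formula. Let $b$ be the branch-width of the hypergraph whose vertices are its variables and whose hyperedges are its clauses. A regular resolution refutation of $\varphi$ can be found in time $|\varphi|^{O(1)}2^{O(b)}$.*

For $T(G,c)$ we have $b\le\mathrm{cw}(G)$, since a recursive splitting of $V$ also splits the clauses.

**Lemma 2.5 ([Jae79, CVZ10]).** *Every 3-edge-connected graph has a random spanning tree $\tau$ such that $\Pr[A\subseteq\tau]\le(2/3)^{|A|}$ for every edge set $A$.*

We include a proof of Lemma 2.5 in Appendix A.

## 3 Every Graph of Large Width Gives a Hard Formula

Our main technical result is the following.

**Theorem 3.1.** *Let $w$ be an integer, and let $G$ be a connected graph with maximum degree at most $w$ and $\mathrm{cw}(G)>4w$. Every algebraic refutation of $T(G,c)$ has size greater than $2^{w/40-1}$.*

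A *weight function* is a probability measure $\mu$ on the vertices. A vertex set $S$ is *balanced* if $1/3\le\mu(S)\le2/3$.

**Definition.** A pair $(H,\mu)$ is *$w$-linked* if all of the following hold:

- $H$ is connected;
- every vertex has degree at most $w$ and weight less than $1/3$;
- $|\delta_H(S)|>w$ for every balanced set $S$.

**Definition.** A family of terms is *safe* for $(H,\mu)$ if there are no terms $t,t'$ in the family, possibly equal, and no balanced set $S$, with $\delta_H(S)\subseteq\mathrm{var}(t)\cup\mathrm{var}(t')$.

The proof of Theorem 3.1 has three steps.

**Lemma 3.2.** *Let $G$ be as in Theorem 3.1, with $w\ge2$. There is a $w$-linked pair $(H,\mu)$, with $H$ 3-edge-connected, and a projection of $T(G,c)$ onto a Tseitin formula on $H$.*

**Lemma 3.3.** *Let $(H,\mu)$ be $w$-linked, with $H$ 3-edge-connected. Let $\mathcal T$ be a family of at most $2^{w/40-1}$ terms. There is a connected spanning subgraph $H'$ of $H$, and an assignment $\rho$ to $E(H)\setminus E(H')$, such that the non-zero terms $t|_\rho$, for $t\in\mathcal T$, form a safe family for $(H',\mu)$.*

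**Lemma 3.4.** *Let $H'$ be connected, and let $\mu$ give every vertex weight less than $1/3$. The terms of an algebraic refutation of a Tseitin formula on $H'$ cannot form a safe family for $(H',\mu)$.*

We first show how the main results follow from these lemmas.

**Proof of Theorem 3.1.** The bound is trivial for $w<2$. Suppose that $w\ge 2$ and that some refutation has size at most $2^{w/40-1}$. By Lemma 3.2 and Observation 2.3, a Tseitin formula on $H$ has a refutation of no larger size. Apply Lemma 3.3 to its terms.

The assignment $\rho$ is a projection onto a Tseitin formula on $H'$, with each fixed value absorbed into the charges of the two endpoints of its edge. We obtain a refutation whose terms form a safe family, contradicting Lemma 3.4. ∎

**Proof of Theorem 1.1.** Let $M$ be the size of an algebraic refutation. By Observation 2.2, $M\ge2$.

Assume first that $G$ has no bridge, and set $w=\lceil\mathrm{cw}(G)/4\rceil-1$. If all degrees are at most $w$, then Theorem 3.1 applies. Otherwise, let $\deg(v)>w$. Every component of $G-v$ receives at least two edges from $v$, so $r(v)\le\deg(v)/2$. Observation 2.2 then gives $M\ge2^{w/2}$. In both cases,
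$$M\ge2^{\mathrm{cw}(G)/160-2}.$$

Now let $G$ be any connected graph. We may assume that $\mathrm{tw}(G)\ge2$, so some 2-connected subgraph $K$ has $\mathrm{tw}(K)=\mathrm{tw}(G)$. Take a spanning forest of $G$ whose trees are rooted at the vertices of $K$, one for each vertex. Set all edges outside $K$ and the forest to 0, and solve along the forest. This projects $T(G,c)$ onto a Tseitin formula on $K$. Since $K$ has no bridge, $M=2^{\Omega(\mathrm{cw}(K))}=2^{\Omega(\mathrm{tw}(G))}$.

This covers polynomial calculus and sum-of-squares. For a resolution refutation with $s$ clauses, Observations 2.1 and 2.2 give $s>|E|$ and an algebraic refutation of size at most $3s^2$. Hence both bounds hold for resolution too. ∎

**Proof of Corollary 1.2.** Set $w=\lceil\mathrm{cw}(G)/4\rceil-1$. Either some degree exceeds $w$, in which case $|T(G,c)|\ge2^w$, or Theorem 3.1 applies. Thus $\mathrm{cw}(G)=O(\log(|T(G,c)|+s))$, and the first assertion follows from Theorem 2.4.

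In the second assertion, the lower bound follows from Theorem 1.1 and from $s\ge|E|+1\ge|V|$. The upper bound follows from Theorem 2.4, since $|T(G,c)|\le|V|2^{\mathrm{cw}(G)}$. It carries over to polynomial calculus and sum-of-squares because both simulate resolution (see Observation 2.1 and [DMR09]). ∎

## 4 From General Graphs to 3-Edge-Connected Graphs

This section proves Lemma 3.2. We first find a weight function, by the usual recursive separator argument. We then remove the small cuts one at a time.

**Claim 4.1.** *There is a weight function $\mu$ for which $(G,\mu)$ is $w$-linked.*

**Proof.** Assume otherwise. We show that every set $X$ with $|X|\ge2$ and $|\delta(X)|\le4w$ splits into two non-empty sets, each with at most $4w$ boundary edges. Starting from $X=V$, this gives $\mathrm{cw}(G)\le4w$, a contradiction.

If $|\delta(X)|\le3w$, split off any single vertex. Its degree is at most $w$, so both parts satisfy the bound.

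Otherwise, let $\mu$ be the distribution of the endpoint in $X$ of a uniformly random edge of $\delta(X)$. Every vertex has weight at most $w/|\delta(X)|<1/3$. Since $(G,\mu)$ is not $w$-linked, some balanced set $S$ has $|\delta(S)|\le w$. The sets $X\cap S$ and $X\setminus S$ have positive weight, so they are non-empty. Each has at most $\frac23\cdot4w+w\le4w$ boundary edges. ∎

**Claim 4.2.** *Let $(G,\mu)$ be $w$-linked, with $w\ge2$, and suppose that $G$ is not 3-edge-connected. There is a $w$-linked pair $(H,\mu')$ with fewer vertices, and a projection of $T(G,c)$ onto a Tseitin formula on $H$.*

**Proof.** Take a minimum non-empty cut. It has one or two edges, and both of its sides induce connected subgraphs. Since $w\ge2$, its sides are not balanced. Let $S$ be the side with $\mu(S)<1/3$. Choose an edge $e$ of the cut, and let $u$ be its endpoint outside $S$. Denote the other edge of the cut, if there is one, by $f$.

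Obtain $H$ by contracting $S\cup\{u\}$ into $u$ and deleting loops. The new vertex $u$ receives the total weight and the total charge of $S\cup\{u\}$.

*The pair $(H,\mu')$ is $w$-linked.* Vertex $u$ loses $e$ and gains at most $f$, so no degree increases. Each cut of $H$ is a cut of $G$ with the same weights on its sides. Finally, $\mu'(u)<2/3$. If $\mu'(u)\ge1/3$, then $S\cup\{u\}$ would be a balanced set of $G$ with $\deg_H(u)\le w$ boundary edges. Hence $\mu'(u)<1/3$.

*The projection.* Every edge of $H$ keeps its variable. If $f$ became a loop, set $x_f=0$. A spanning tree of $G[S]$, together with $e$, forms a tree rooted at $u$. Set all other edges of $G[S]$ to 0, and solve along this tree.

Consider the tree edge directly above a subtree with vertex set $Y$. Its value is $c(Y)+x_f$ modulo 2 if $f$ has an endpoint in $Y$, and $c(Y)$ otherwise. It is therefore a constant or a literal. No vertex of $S$ is violated. Summing the constraints of $S\cup\{u\}$ shows that $u$ is violated in $G$ exactly when it is violated in $H$. The other constraints are unchanged. ∎

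Lemma 3.2 follows by applying Claim 4.1, and then applying Claim 4.2 until the graph is 3-edge-connected.

## 5 A Connected Part and an Expanding Part

This section proves Lemma 3.3. The main tool is the following graph-theoretic statement.

**Theorem 5.1.** *Let $(H,\mu)$ be $w$-linked, with $H$ 3-edge-connected. There is a random connected spanning subgraph $H'$ such that, for all edge sets $F$ and $U$:*

1. $\mathbf E\big[2^{-|F\setminus E(H')|}\big]\le(11/12)^{|F|}$;
2. $\Pr\big[\delta_{H'}(S)\subseteq U\text{ for some balanced set }S\big]\le2^{2|U|-w}$.

**Proof.** Let $\tau$ be the random spanning tree of Lemma 2.5. Independently, let $R$ contain each edge of $H$ with probability $1/2$, with all choices independent. Set $E(H')=\tau\cup R$.

*Many edges are deleted.* Condition on $\tau$. Each edge of $F\setminus\tau$ independently contributes a factor 1 or $1/2$ to the expression in (1), with equal probability. The conditional expectation is therefore $\prod_{e\in F}\big(\frac34+\frac14\mathbf 1[e\in\tau]\big)$. Expanding the product and applying Lemma 2.5, we get
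$$\mathbf E\big[2^{-|F\setminus E(H')|}\big]=\sum_{A\subseteq F}\Big(\frac34\Big)^{|F|-|A|}\Big(\frac14\Big)^{|A|}\Pr[A\subseteq\tau]\le\Big(\frac34+\frac16\Big)^{|F|}=\Big(\frac{11}{12}\Big)^{|F|}.$$

*The groups are joined.* Condition on $\tau$ again. Deleting $U$ breaks $\tau$ into at most $|U|+1$ subtrees, which we call *groups*. If $\delta_{H'}(S)\subseteq U$, then $S$ is a union of groups. Up to complementation, there are at most $2^{|U|}$ such unions, and they do not depend on $R$.

Fix a balanced union $S$ of groups. At least $w-|U|$ edges of $\delta_H(S)$ lie outside $U$. If $\delta_{H'}(S)\subseteq U$, then $R$ misses all of them. This happens with probability at most $2^{|U|-w}$. The union bound gives (2). ∎

**Proof of Lemma 3.3.** Sample $H'$ from Theorem 5.1, and let $\rho$ assign independent uniform bits to the other edges. Let $N=|\mathcal T|$. Call a term *long* if $|\mathrm{var}(t)|>w/5$, and *short* otherwise.

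Given $H'$, the function $t|_\rho$ is non-zero with probability exactly $2^{-|\mathrm{var}(t)\setminus E(H')|}$. Since $(12/11)^8>2$, a long term survives with probability at most
$$(11/12)^{w/5}\le2^{-w/40}.$$

For two short terms $t,t'$, the set $U=\mathrm{var}(t)\cup\mathrm{var}(t')$ has at most $2w/5$ edges. It contains $\delta_{H'}(S)$ for some balanced $S$ with probability at most $2^{-w/5}$.

Since $N\le2^{w/40-1}$, the probability that any of these events occurs is at most
$$N\cdot2^{-w/40}+N^2\cdot2^{-w/5}\le\frac12+\frac14<1.$$
Fix an outcome in which none occurs. Only short terms survive, and restricting a term can only shrink its edge set. The surviving terms therefore form a safe family. ∎

## 6 Safe Terms Do Not Refute the Formula

This section proves Lemma 3.4. All cuts are taken in $H'$, and $c$ denotes the charge function on $H'$. Assume for contradiction that the terms of some refutation form a safe family.

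For an edge set $A$, let $\chi_A(x)=(-1)^{\sum_{e\in A}x_e}$. Since the characteristic is not 2, these functions form a basis of all functions from $\{0,1\}^{E(H')}$ to $\mathbb F$. They satisfy $\chi_A\chi_B=\chi_{A\triangle B}$.

Let $\mathcal A$ consist of all subsets of the sets $\mathrm{var}(t)$, where $t$ ranges over the terms of the refutation. Let $W$ be the span of $\{\chi_A: A\in\mathcal A\}$. A term $t$ is a combination of the $\chi_A$ with $A\subseteq\mathrm{var}(t)$. Thus every line, and every $q_j$, lies in $W$.

Define a linear functional $L$ on all functions by
$$L(\chi_A)=\begin{cases}(-1)^{c(S)}&\text{if }A=\delta(S)\text{ for a set }S\text{ with }\mu(S)<1/3,\\0&\text{otherwise.}\end{cases}$$
Since $H'$ is connected, at most one such set $S$ exists for each $A$. Taking $S=\emptyset$ shows that $L(1)=1$.

**Claim 6.1.** *Let $A,B,C\in\mathcal A$, and suppose that $A\triangle B$ is a cut. Then*
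$$L(\chi_A\chi_C)=L(\chi_A\chi_B)\cdot L(\chi_B\chi_C).$$

**Proof.** If $B\triangle C$ is not a cut, then neither is $A\triangle C$, and both sides vanish.

Otherwise $A\triangle B$, $B\triangle C$ and $A\triangle C$ are all cuts. Each is contained in $\mathrm{var}(t)\cup\mathrm{var}(t')$ for some terms $t,t'$. By safety, they have sides $S_1,S_2,S_3$, respectively, of weight less than $1/3$.

The set $S_1\triangle S_2$ has boundary $A\triangle C$, so it equals $S_3$ or the complement of $S_3$. Its weight is less than $2/3$, while the complement of $S_3$ has weight greater than $2/3$. Hence $S_1\triangle S_2=S_3$, and $c(S_3)\equiv c(S_1)+c(S_2)\pmod 2$. ∎

Call $p\in W$ *null* if $L(p\chi_B)=0$ for every $B\in\mathcal A$.

**Claim 6.2.** *Every line of the refutation is null.*

**Proof.** We use induction on the lines. A linear combination of null functions is null, so two cases remain.

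*Case 1: an axiom.* Let $t$ be an axiom at $v$, and fix $B\in\mathcal A$. For every $A\subseteq\mathrm{var}(t)$, both $A$ and $A\triangle\delta(v)$ belong to $\mathcal A$. Since $\mu(v)<1/3$, Claim 6.1 gives
$$L(\chi_{A\triangle\delta(v)}\chi_B)=L(\chi_{\delta(v)})\,L(\chi_A\chi_B)=(-1)^{c(v)}L(\chi_A\chi_B).$$
By linearity, $L(t\chi_{\delta(v)}\chi_B)=(-1)^{c(v)}L(t\chi_B)$. On the other hand, $v$ is violated whenever $t=1$, so $t\chi_{\delta(v)}=-(-1)^{c(v)}t$. It follows that $2L(t\chi_B)=0$, and so $t$ is null.

*Case 2: a product.* Let $p$ be a null line, and let $p'=\frac12(1\pm\chi_{\{e\}})p$ be its product with a literal of $e$. It suffices to show that $\chi_{\{e\}}p$ is null.

Write $p=\sum_Aa_A\chi_A$, summing over the sets with $a_A\ne0$, and let $A^e=A\triangle\{e\}$. Both $p$ and $p'$ lie in $W$, and hence so does $\chi_{\{e\}}p=\sum_Aa_A\chi_{A^e}$. By linear independence, all the sets $A$ and $A^e$ in these sums belong to $\mathcal A$.

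Fix $B\in\mathcal A$. If none of the sets $B\triangle A^e$ is a cut, then $L(\chi_{\{e\}}p\chi_B)=0$. Otherwise, choose $A_0$ with $a_{A_0}\neq0$ such that $B\triangle A_0^e$ is a cut. Apply Claim 6.1 to $B$, $A_0^e$ and $A^e$. Since $A_0^e\triangle A^e=A_0\triangle A$, we get
$$L(\chi_B\chi_{A^e})=L(\chi_B\chi_{A_0^e})\cdot L(\chi_{A_0}\chi_A).$$
Multiplying by $a_A$ and summing over $A$ gives
$$L(\chi_{\{e\}}p\chi_B)=L(\chi_B\chi_{A_0^e})\cdot L(p\chi_{A_0})=0.\qquad∎$$

**Claim 6.3.** *If $\mathbb F=\mathbb R$ and $q\in W$, then $L(q^2)\ge0$.*

**Proof.** Call two sets of $\mathcal A$ equivalent if their symmetric difference is a cut. Choose a representative $A_K$ from each equivalence class $K$. If $A$ and $B$ lie in different classes, then $L(\chi_A\chi_B)=0$. If both lie in $K$, then Claim 6.1 gives $L(\chi_A\chi_B)=L(\chi_A\chi_{A_K})L(\chi_B\chi_{A_K})$. Expanding $q$, we obtain
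$$L(q^2)=\sum_KL(q\chi_{A_K})^2\ge0.\qquad∎$$

Let $p$ be the last line. Since $\emptyset\in\mathcal A$, Claim 6.2 gives $L(p)=0$. But if $p=1$, then $L(p)=1$. If $p=1+\sum_jq_j^2$ over the reals, then $L(p)\ge1$ by Claim 6.3. This contradiction proves Lemma 3.4.

## Appendix A Proofs Omitted from Section 2

**Proof of Observation 2.1.** We may assume that no clause is tautological. Represent each clause by the term that equals 1 exactly when the clause is false. Initial clauses become axioms, and the empty clause becomes the constant 1.

Suppose that $C\vee x_e$ and $D\vee\neg x_e$ are resolved, and let $t$ represent $C\vee D$. Multiplying the term of each premise by at most $|E|$ literals yields $t(1-x_e)$ and $tx_e$, whose sum is $t$. This step writes at most $2|E|+1\le3|E|$ terms. ∎

**Proof of Observation 2.2.** Fix $v$. Call an assignment to $\delta(v)$ *consistent* if, for every component $K$ of $G-v$, the edges between $v$ and $K$ sum to $c(K)$ modulo 2. There are $2^{\deg(v)-r(v)}$ consistent assignments.

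Extend one of them by solving along a spanning tree of each component, with all other edges set to 0. Consistency ensures that the roots are satisfied too. The resulting assignment $x$ violates only $v$.

The last line is non-zero at $x$, so some axiom $t$ of the refutation has $t(x)=1$. This term can be an axiom only at $v$, and it fixes $\delta(v)$ as $x$ does. Different vertices and different consistent assignments therefore give different axioms.

Finally, $r(v)$ is at most the degree of $v$ in any spanning tree, so $\sum_vr(v)\le2|V|-2$. Using $2^a\ge a+1$ for integers $a\geq0$, and $|E|\ge|V|-1$, we get
$$\sum_v2^{\deg(v)-r(v)}\ge2|E|-|V|+2\ge|E|+1.\qquad∎$$

**Proof of Lemma 2.5.** Doubling every edge gives a 6-edge-connected graph. Every $2k$-edge-connected graph has $k$ edge-disjoint spanning trees [NW61, Tut61]. So the original graph has three spanning trees, with each edge in at most two of them. Their average is a point of the spanning tree polytope whose coordinates are all at most $2/3$.

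It remains to show that every point $z$ of this polytope admits a random spanning tree with $\Pr[A\subseteq\tau]\le\prod_{e\in A}z_e$ for all $A$. We use induction on the dimension of the smallest face containing $z$. If $z$ is a vertex, take the corresponding tree.

Otherwise, choose an edge of that face. As in every matroid base polytope, it is parallel to $\mathbf 1_e-\mathbf 1_f$ for some $e\neq f$. The line through $z$ in this direction leaves the face at two points $z',z''$, which lie in faces of smaller dimension. Write $z=\lambda z'+(1-\lambda)z''$, and mix their distributions with weights $\lambda$ and $1-\lambda$.

Along this line, the product of the coordinates in $A$ is either affine in the parameter $s$, or a non-negative multiple of $(z_e+s)(z_f-s)$. It is therefore concave, and the bound holds for the mixture. ∎

## References

[AH19] A. Atserias and T. Hakoniemi. Size-degree trade-offs for sums-of-squares and Positivstellensatz proofs. *CCC*, 2019.

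[AKS82] M. Ajtai, J. Komlós and E. Szemerédi. Largest random component of a $k$-cube. *Combinatorica* 2, 1982.

[AR11] M. Alekhnovich and A. Razborov. Satisfiability, branch-width and Tseitin tautologies. *Computational Complexity* 20, 2011. Preliminary version in *FOCS*, 2002.

[BGIP01] S. Buss, D. Grigoriev, R. Impagliazzo and T. Pitassi. Linear gaps between degrees for the polynomial calculus modulo distinct primes. *J. Comput. Syst. Sci.* 62, 2001.

[BP96] P. Beame and T. Pitassi. Simplified and improved resolution lower bounds. *FOCS*, 1996.

[BW01] E. Ben-Sasson and A. Wigderson. Short proofs are narrow—resolution made simple. *J. ACM* 48, 2001.

[CM23] A. de Colnet and S. Mengel. Characterizing Tseitin-formulas with short regular resolution refutations. *J. Artif. Intell. Res.* 76, 2023.

[CN19] J. Chuzhoy and R. Nimavat. Large minors in expanders. Preprint, 2019.

[CVZ10] C. Chekuri, J. Vondrák and R. Zenklusen. Dependent randomized rounding via exchange properties of combinatorial structures. *FOCS*, 2010.

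[DMR09] S. Dantchev, B. Martin and M. Rhodes. Tight rank lower bounds for the Sherali–Adams proof system. *Theor. Comput. Sci.* 410, 2009.

[DR01] S. Dantchev and S. Riis. "Planar" tautologies hard for resolution. *FOCS*, 2001.

[GIRS23] N. Galesi, D. Itsykson, A. Riazanov and A. Sofronova. Bounded-depth Frege complexity of Tseitin formulas for all graphs. *Ann. Pure Appl. Logic* 174, 2023.

[Gri01] D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. *Theor. Comput. Sci.* 259, 2001.

[Haj26] M. Hajiaghayi. A polynomial-time sixth-power excluded grid theorem. arXiv:2611.16755, 2026.

[IPS99] R. Impagliazzo, P. Pudlák and J. Sgall. Lower bounds for the polynomial calculus and the Gröbner basis algorithm. *Computational Complexity* 8, 1999.

[IRS22] D. Itsykson, A. Riazanov and P. Smirnov. Tight bounds for Tseitin formulas. *SAT*, 2022.

[IRSS21] D. Itsykson, A. Riazanov, D. Sagunov and P. Smirnov. Near-optimal lower bounds on regular resolution refutations of Tseitin formulas for all constant-degree graphs. *Computational Complexity* 30, 2021.

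[Jae79] F. Jaeger. Flows and generalized coloring theorems in graphs. *J. Combin. Theory Ser. B* 26, 1979.

[Nim23] R. Nimavat. *Graph Theory and Its Uses in Graph Algorithms and Beyond*. PhD thesis, Toyota Technological Institute at Chicago, 2023. arXiv:2308.15473.

[NW61] C. St. J. A. Nash-Williams. Edge-disjoint spanning trees of finite graphs. *J. London Math. Soc.* 36, 1961.

[RST94] N. Robertson, P. Seymour and R. Thomas. Quickly excluding a planar graph. *J. Combin. Theory Ser. B* 62, 1994.

[Tse68] G. S. Tseitin. On the complexity of derivation in propositional calculus. *Studies in Constructive Mathematics and Mathematical Logic, Part II*, 1968.

[Tut61] W. T. Tutte. On the problem of decomposing a graph into $n$ connected factors. *J. London Math. Soc.* 36, 1961.

[Urq87] A. Urquhart. Hard examples for resolution. *J. ACM* 34, 1987.
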